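\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\bE}{\overline{\mathcal E}}
\newcommand{\bB}{\overline{\mathcal B}}

\begin{document}

\title[Leray solutions from a lattice gas]
{Leray solutions as the incompressible limit of a lattice gas with
mesoscopic jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the incompressible limit of the Beltr\'an--Landim lattice gas
globally in time, for square integrable data, in every dimension, for
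every finite set of velocities and around every product equilibrium.
Neither a smooth solution nor a spectral gap is assumed. The limit
points are Leray solutions which satisfy the strong energy inequality,
and the state of the gas remains close in entropy to the corresponding
mixture of local Gibbs states. For isotropic velocity sets, away from
density $1/2$, the limit is the Navier--Stokes equation with pressure.
\end{abstract}

\maketitle

\section{Introduction}

Stochastic lattice gases are among the few microscopic systems from
which the equations of an incompressible fluid can be derived. For
perturbations of order $N^{-1}$ of a constant profile, $N^{-1}$ being
the lattice spacing, Esposito, Marra and Yau \cite{emy} obtained smooth
solutions in dimension $d\ge 3$. Quastel and Yau \cite{qy} obtained
global weak solutions and large deviations in dimension $3$. Both works
rest on the non-gradient method and on a multi-scale analysis.

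Beltr\'an and Landim \cite{bl} reached all dimensions by considering
perturbations of order $N^{-b}$, an asymmetry of order $N^{-a}$ and
jumps of length $N^{1-a-b}$. They showed that the entropy with respect
to a local Gibbs state remains $o(N^{d-2b})$. Their theorem requires a
smooth solution, a polynomial spectral gap, which they proved for one
set of velocities, and restrictions on $a$, $b$ which depend on that
gap. It is stated at density $1/2$, where the limit equation has no
unknown pressure to enforce incompressibility.

Jara, Landim and Tsunoda \cite{jlt} treated local jumps for a single
species. Van Meurs, Tsunoda and Xu \cite{mtx1} did so for gases with
collisions, and proved the gap for a larger class of velocities. In
\cite{mtx2} they added a site exchange dynamics and derived the
Navier--Stokes equation with pressure in every dimension $d\ge2$, for
$b<d/(2d^2+3d+2)$ and with a rate. These three works concern classical
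solutions.

In this article we remove the smoothness and the spectral gap
assumptions from the theorem of \cite{bl}, and we cover all $a,b>0$ for
which the model is defined and a law of large numbers is possible. The
velocities and the reference equilibrium are arbitrary. The initial
profile need only be square integrable, and it may carry sound waves.
We show that the limit points are almost surely Leray solutions, with
the strong energy inequality, and that the entropy estimate, integrated
in time, holds whether or not singularities form. If $d\le 2$, or if a
solution exists in a Prodi--Serrin class, the whole sequence converges
and the entropy is $o(N^{d-2b})$ at every time. For isotropic velocity
sets at density different from $1/2$, the solenoidal part of the
momentum solves
\begin{equation}\label{ns}
\partial_t\varphi+c_*\,\varphi\cdot\nabla\varphi+\nabla p=\Delta\varphi\;,
\qquad \operatorname{div}\varphi=0\;,
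\end{equation}
with an explicit constant $c_*$. We also treat the strongly asymmetric
case $a=0$, $b<1$, where the viscosity acquires a Green--Kubo correction
given by a finite linear system. We know of no earlier derivation, from
a lattice gas, of the almost sure strong energy inequality or of the
entropy estimate for weak solutions.

In dimension $d\ge3$, in the absence of a regular solution, we obtain
convergence only along subsequences. We give no rates, and we do not
treat the point $(a,b)=(0,1)$, which is the scaling of \cite{emy,qy}.

The proof does not differentiate the relative entropy. Quadratic terms
are replaced directly by functions of finitely many Fourier modes. For
this we use an integration by parts along a flow, an idea of Jara and
Menezes \cite{jm}, which we apply in Fourier variables and up to the
macroscopic scale. Collisions enter only through linear algebra at one
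site, which is why no gap is needed. For $a=0$ we correct the test
functions, in the spirit of the fluctuation--dissipation equation of
\cite{emy}. The energy inequality comes from comparing a forward and a
backward martingale, as in \cite{lz}, and from following the logarithm
of the density along trajectories, as in \cite{sei}. A link between time
reversal and the energy inequality was found for stochastic
Navier--Stokes equations by Gess, Heydecker and Wu \cite{ghw}. Sound
waves are filtered by the method of Schochet \cite{sch} and of Lions and
Masmoudi \cite{lm}. The resulting equations are of the type studied by
Jiang and Levermore \cite{jl}.

Section \ref{sec2} contains the notation and the results. The
replacement estimates are proved in Section \ref{sec3} and the main
theorem in Section \ref{sec4}, up to a local equilibrium estimate which
is the subject of Section \ref{sec5}. In Section \ref{sec6} we examine
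the limit equation.

\section{Notation and Results}\label{sec2}

Fix $d\ge1$, a time $T>0$ and a finite set $\mc V\subset\bb R^d$. No
symmetry of $\mc V$ is assumed. Let $\bb T_N^d$ be the discrete torus
and $X_N=(\{0,1\}^{\mc V})^{\bb T_N^d}$. For $\eta\in X_N$ we write
$\eta_x=\{\eta(x,v):v\in\mc V\}$. Fix exponents such that
\begin{equation}\label{ab}
a\ge0\;,\qquad a+b\le1\;,\qquad 0<b<\min\{1,d/2\}\;,
\end{equation}
and set
\[
M=\lfloor N^{1-a-b}\rfloor\;,\qquad \eps=MN^{a-1}\sim N^{-b}\;,\qquad
R=\eps^2N^d\sim N^{d-2b}\;.
\]
Note that
\begin{equation}\label{scales}
M=o(N)\;,\qquad N^{d-2}+\log N=o(R)\;,\qquad M^2N^{d-2}=N^{-2a}R\;.
\end{equation}

Let $\Lambda_M=\{-M,\dots,M\}^d$. The jump rates are those of \cite{bl}:
\[
p_N(z,v)=\frac{A_M}{M^{d+2}}\big\{2+N^{-a}q_M(z,v)\big\}\,
\mb 1\{z\in\Lambda_M\}\;,
\]
where $q_M$ is bounded uniformly in $M$ and
\[
\frac{A_M}{M^{d+2}}\sum_{z\in\Lambda_M}z_iz_j=\delta_{i,j}\;,\qquad
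\frac{A_M}{M^{d+1}}\sum_{z\in\Lambda_M}q_M(z,v)\,z=v\;.
\]
Thus $\sum_z z\,p_N(z,v)=v/(N\eps)$. An example is
$q_M(z,v)=z\cdot v/M$. If $a=0$ we also assume that $q_M$ is odd in $z$
and that $|q_M|\le2$. We denote by $p_N^s$, $p_N^{o}$ the even and odd
parts of $p_N$ in $z$.

Let $T_{x,y,v}$ be the map which exchanges $\eta(x,v)$ and $\eta(y,v)$.
Let $\mc Q$ be the set of quadruples $q=(v,w,v',w')$ of distinct
velocities with $v+w=v'+w'$. The involution $T_{x,q}$ exchanges the
values $(1,1,0,0)$ and $(0,0,1,1)$ of these four occupation variables at
$x$, and fixes the configurations showing neither value. The process
$\eta(t)$ has semigroup $S_t^N$ and generator
$\mc L_N=N^2(\mc L_N^{ex}+\mc L_N^c)$, where
\begin{align*}
\mc L_N^{ex}f&=\sum_{x,z,v}p_N(z,v)\,\eta(x,v)[1-\eta(x+z,v)]\,
(f\circ T_{x,x+z,v}-f)\;,\\
\mc L_N^cf&=\frac12\sum_{x}\sum_{q\in\mc Q}(f\circ T_{x,q}-f)\;.
\end{align*}
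We write $\bb P_\mu$, $\bb E_\mu$ for the process started from $\mu$,
and $H_N(\cdot|\cdot)$ for the relative entropy.

\subsection{The invariant states}
The space of collision invariants is
\[
\mc K=\{U\in\bb R^{\mc V}:U_v+U_w=U_{v'}+U_{w'}
\text{ for all }(v,w,v',w')\in\mc Q\}\;.
\]
It contains the affine functions of $v$, which correspond to mass and
momentum. Fix $\lambda\in\mc K$ and let
$\theta_v=e^{\lambda_v}/(1+e^{\lambda_v})$,
$\chi_v=\theta_v(1-\theta_v)$. Let $m$ be the product measure on
$\{0,1\}^{\mc V}$ with densities $\theta_v$, and $\nu$ the product of
copies of $m$ on $X_N$. All the involutions above preserve $\nu$. This
measure is invariant, and the adjoint $\mc L_N^*$ in $L^2(\nu)$ is
obtained by replacing $p_N(z,v)$ with $p_N(-z,v)$.

Elements of $\bb R^{\mc V}$ are multiplied componentwise. We use the
scalar product $(U,U')=\sum_v\chi_vU_vU'_v$ and denote by $\Pi$ the
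orthogonal projection on $\mc K$. The associated scalar product and norm
of $L^2(\bb T^d;\bb R^{\mc V})$ are $\<\cdot,\cdot\>$ and $\|\cdot\|$,
and $\mc H=L^2(\bb T^d;\mc K)$. With
$\bar\eta(x,v)=\eta(x,v)-\theta_v$, the empirical field and its
conserved part are
\[
U^N_v(u)=\frac{\bar\eta(\lfloor Nu\rfloor,v)}{\eps\chi_v}\;,\qquad
Y^N=\Pi U^N\;.
\]
For $\Phi\in\mc H$, the local Gibbs state $\nu^N_\Phi$ is the
probability measure whose density with respect to $\nu$ is proportional
to $\exp\{R\<U^N,\Phi\>\}$. It is the product measure with chemical
potential $\lambda+\eps\Phi$, averaged over each lattice cell.

\subsection{A one-site problem}
A function $\zeta$ on $\{0,1\}^{\mc V}$ is \emph{centered} if
$E_m[\zeta]=0$. It is then a multilinear polynomial without constant
term in the variables $\bar\xi(v)=\xi(v)-\theta_v$. Write
$U\cdot\bar\xi=\sum_vU_v\bar\xi(v)$ and
$\zeta[U]=E_m[\zeta\;U\cdot\bar\xi\,]$. We call a centered $\zeta$
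\emph{fast} if $\zeta[U]=0$ for all $U\in\mc K$.

Let $\mc N$ be the operator which annihilates the monomials of degree
one and multiplies those of degree $j\ge2$ by $j$. Let $L^c$ be the
collision generator at one site. Both are symmetric in $L^2(m)$.

\begin{lemma}\label{site}
For each $J\in\mc K^\perp$ there is a unique fast function $\Psi_J$ such
that $L^c\Psi_J=0$ and $J\cdot\bar\xi-\mc N\Psi_J$ belongs to the range
of $L^c$. It is linear in $J$, and $E_m[\Psi_J\,\mc N\Psi_J]>0$ if
$J\ne0$.
\end{lemma}

\begin{proof}
Consider the non-negative form $E_m[\Psi\,\mc N\Psi']$ on the centered
functions in $\ker L^c$. Its null space consists of the linear functions
in $\ker L^c$, that is, of the $U\cdot\bar\xi$ with $U\in\mc K$. The
functional $\Psi'\mapsto E_m[(J\cdot\bar\xi)\Psi']$ vanishes on this
null space, so it is represented by a unique fast $\Psi_J\in\ker L^c$.
This means that $J\cdot\bar\xi-\mc N\Psi_J$ is orthogonal to $\ker L^c$.
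If $\mc N\Psi_J=0$, then $J\cdot\bar\xi$ is in the range of $L^c$. It
therefore vanishes on the configurations with at most one particle, and
$J=0$.
\end{proof}

\subsection{Incompressible limit}
A \emph{test function} is a trigonometric polynomial
$G:\bb T^d\to\mc K$. Let $P_n$ be the projection on the Fourier modes
$|k|\le n$. Define
\[
(\mc DG)_v=v\cdot\nabla G_v\;,\qquad AG=\Pi(1-2\theta)\mc DG\;,\qquad
J_G=(1-2\theta)\mc DG-AG\;.
\]
The operator $A$ is skew-adjoint on $\mc H$ and generates the sound
waves. The dissipation and the nonlinearity are given by
\begin{align*}
\mc E(U,G)&=\<\nabla U,\nabla G\>+\frac{\mb 1\{a=0\}}6
\int_{\bb T^d}E_m\big[\Psi_{J_U(u)}\,\mc N\Psi_{J_G(u)}\big]\,du\;,\\
\mc B(U,U',G)&=\frac12\big\<UU',\,(1-6\chi)\mc DG-(1-2\theta)AG\big\>\;.
\end{align*}

Each $e^{\tau A}$ acts as a unitary matrix on each Fourier mode. Hence
the strong closure $\bb G$ of $\{e^{\tau A}:\tau\in\bb R\}$ is a compact
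group, and means over $\tau$ are integrals with respect to its Haar
measure $dg$. Set
\[
\bE(U,G)=\int_{\bb G}\mc E(gU,gG)\,dg\;,\qquad
\bB(U,U',G)=\int_{\bb G}\mc B(gU,gU',gG)\,dg\;.
\]
The form $\bE$ is diagonal in the Fourier modes and
$\|\nabla U\|^2\le\bE(U,U)\le C\|\nabla U\|^2$.

A \emph{weak solution} is a weakly continuous path $W:[0,T]\to\mc H$
which belongs to $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ and satisfies
\begin{equation}\label{eq}
\<W_t,G\>-\<W_0,G\>=\int_0^t\big\{-\bE(W_s,G)+\bB(W_s,W_s,G)\big\}\,ds
\end{equation}
for all $t$ and all test functions $G$. It satisfies the \emph{energy
inequality from $s$} if
\begin{equation}\label{en}
\frac12\|W_t\|^2+\int_s^t\bE(W_\tau,W_\tau)\,d\tau\le\frac12\|W_s\|^2
\qquad\text{for all }t\in[s,T]\;.
\end{equation}
It is a \emph{Leray solution} if \eqref{en} holds for $s=0$ and for
almost every $s$. This last property is the strong energy inequality.

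\subsection{Statement of the results}
Let
\[
W^N_t=e^{tA/\eps}\,Y^N(\eta(t))\;.
\]
We regard $W^N$ as an element of $D([0,T],\mc X)$, where $\mc X$ is the
space of sequences of Fourier coefficients with the product topology.

\begin{theorem}\label{main}
Assume \eqref{ab}.
\begin{itemize}
\item[(a)] If $H_N(\mu^N|\nu)=O(N^{d-2b})$, the laws of $W^N$ under
$\bb P_{\mu^N}$ are tight. Every limit point $\bb Q$ is concentrated on
weak solutions which satisfy the energy inequality from almost every $s$.
\end{itemize}
Suppose now that $H_N(\mu^N|\nu^N_\Phi)=o(N^{d-2b})$ for some
$\Phi\in\mc H$. Then {\rm(a)} applies, and the following holds along any
subsequence which converges to $\bb Q$.
\begin{itemize}
\item[(b)] $\bb Q$ is concentrated on Leray solutions with $W_0=\Phi$.
\item[(c)] Let $\nu^N_t=\int\nu^N_{e^{-tA/\eps}W_t}\,\bb Q(dW)$. Then
\[
\int_0^TH_N(\mu^NS^N_t\,|\,\nu^N_t)\,dt=o(N^{d-2b})\;.
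\]
Moreover, $H_N(\mu^NS^N_t|\nu^N_t)=o(N^{d-2b})$ at each $t$ for which
\eqref{en}, with $s=0$, is $\bb Q$-almost surely an equality.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Assume \eqref{ab} and $H_N(\mu^N|\nu^N_\Phi)=o(N^{d-2b})$ for some
$\Phi\in\mc H$. Suppose that $d\le2$, or that some weak solution
starting from $\Phi$ satisfies
\begin{equation}\label{ps}
\int_0^T\sup_{\tau\in\bb R}\|e^{\tau A}W_t\|_{L^p}^r\,dt<\infty\;,\qquad
\frac2r+\frac dp=1\;,\quad \max\{d,2\}<p\le\infty\;.
\end{equation}
Then the Leray solution $W$ starting from $\Phi$ is unique. For every
$0\le t\le T$,
\[
H_N\big(\mu^NS^N_t\,\big|\,\nu^N_{e^{-tA/\eps}W_t}\big)=o(N^{d-2b})\;,
\]
and $\<W^N_t,G\>\to\<W_t,G\>$ in $L^1(\bb P_{\mu^N})$ for all $G\in\mc H$.
\end{corollary}

If $\lambda=0$, then $A=0$, $J_G=0$ and \eqref{eq} becomes
$\partial_tW=\Delta W+\frac14\Pi\mc D(W^2)$. Suppose further, as in
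\cite{bl}, that $\mc V$ is invariant under reflections and permutations
of the coordinates and that $\mc K$ consists of the affine functions.
Put $B=\sum_vv_1^2$ and $W_v=4(\varphi_0/|\mc V|+v\cdot\varphi/B)$. One
obtains the system for $(\varphi_0,\varphi)$ of
\cite[Section 2.3]{bl}, and \cite[Theorem 2.1]{bl} concerns its smooth
solutions with $\varphi_0$ constant and $\operatorname{div}\varphi=0$.
The chemical potentials used there differ from ours by $o(\eps)$, which
changes the entropies by $o(R)$, by \eqref{mgf} and \eqref{l2} below.
Corollary \ref{cor} therefore contains that theorem.

For $a>0$ the range \eqref{ab} cannot be enlarged. The condition
$a+b\le1$ says that $M\ge1$, and it implies $b<1$. If $2b\ge d$, then
already under $\nu$ the variable $\<U^N,G\>$ is asymptotically Gaussian
with variance $\|G\|^2/R$, which does not vanish, and there is no law of
large numbers.

Denote by $\mb P$ the projection on divergence free fields, and by
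$\varphi^N(u)=\eps^{-1}\sum_vv\,\eta(\lfloor Nu\rfloor,v)$ the empirical
momentum.

\begin{theorem}\label{thmns}
Assume \eqref{ab}, $a>0$ and $d\ge2$. Suppose that $\mc V$ is invariant
under reflections and permutations of the coordinates, that $\mc K$
consists of the affine functions, and that
$\sum_vv_1^4=3\sum_vv_1^2v_2^2>0$. Let $\theta_v=\theta\ne1/2$ for all
$v$, and set
\[
c_*=\frac{1-6\chi}{\chi B^2}\sum_vv_1^2v_2^2\;.
\]
Let $\Phi_v=\rho+v\cdot\varphi^{\rm in}/(\chi B)$, where $\rho$ and
$\varphi^{\rm in}$ are square integrable, and assume that
$H_N(\mu^N|\nu^N_\Phi)=o(N^{d-2b})$. Then the laws of $\mb P\varphi^N$
are tight. Their limit points are concentrated on Leray solutions of
\eqref{ns} with datum $\mb P\varphi^{\rm in}$ which satisfy the strong
energy inequality.

Suppose in addition that $\rho$ is constant and
$\operatorname{div}\varphi^{\rm in}=0$. If $d=2$, or if \eqref{ns} has a
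Leray solution $\varphi\in L^r(0,T;L^p)$ with this datum and $r,p$ as in
\eqref{ps}, then for every $0\le t\le T$
\[
H_N\big(\mu^NS^N_t\,\big|\,\nu^N_{\rho+v\cdot\varphi(t)/(\chi B)}\big)
=o(N^{d-2b})\;.
\]
\end{theorem}

Such velocity sets exist. For $d=2$, add to $\{-1,0,1\}^2$ the orbits of
$(2,1)$, $(2,2)$, $(3,0)$. The two fourth moments are $300$ and $100$.
For $d=3$, add to $\{-1,0,1\}^3$ the orbits of $(2,0,0)$, $(2,1,1)$,
$(2,2,1)$, $(3,0,0)$, $(3,1,1)$. The moments are $1284$ and $428$. In
both cases a collision invariant has equal increments on disjoint
parallel unit edges of the cube, so it is affine there. Each added
vector $v$ satisfies $v+0=v'+w'$ for two distinct non-zero vectors
listed earlier, so the invariant is affine on $\mc V$.

Theorem \ref{main} also covers Model II of \cite{emy}, the orbit of
$(1,1,\varpi)$ with $\varpi$ irrational. Its space $\mc K$ is larger,
however, since it contains the coefficient of $\varpi$ in
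$v_1\in\bb Z+\varpi\bb Z$.

\section{Replacement estimates}\label{sec3}

In this section and the next two we assume that
$H_N(\mu^N|\nu)\le C_0R$. Convergence in probability refers to
$\bb P_{\mu^N}$. The constants $c,C>0$ do not depend on $N$ or on the
cutoff $n$, and $N$ is always large.

\subsection{Entropy and Dirichlet form}
Let $f_t=d\mu^NS_t^N/d\nu$ and
$D_N(f)=-\int\sqrt f\,\mc L_N\sqrt f\,d\nu$. We use three standard facts
\cite[Appendix 1]{kl}, whose proofs need only the invariance of $\nu$:
\begin{gather}
H_N(\mu^NS_t^N|\nu)+\int_0^tD_N(f_s)\,ds\le C_0R\;,\label{prod}\\
\bb P_{\mu^N}(\mc A)\le
\frac{C_0R+\log2}{\log(1+1/\bb P_\nu(\mc A))}\;,\label{transfer}\\
\log\bb E_\nu\Big[e^{\int_0^tV(s,\eta(s))ds}\Big]\le
\int_0^t\sup_f\Big\{\int V(s,\cdot)f\,d\nu-D_N(f)\Big\}\,ds\;.\label{fk}
\end{gather}
Here $\mc A$ is any event and the supremum is over densities. The total
jump rate is at most $CN^{d+2}$. Hence, by stationarity, for
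$\mc A\subset X_N$,
\begin{equation}\label{visit}
\bb P_\nu\big(\eta(t)\in\mc A\text{ for some }t\le T\big)
\le CN^{d+2}\nu(\mc A)\;.
\end{equation}

We have $\log E_m[e^{y\bar\xi(v)}]=\chi_vy^2/2+O(y^2\min\{1,|y|\})$.
Therefore, for $\Phi\in L^2(\bb T^d;\bb R^{\mc V})$,
\begin{equation}\label{mgf}
\frac1R\log\int e^{R\<U^N,\Phi\>}d\nu\le C\|\Phi\|^2\;,\qquad
\lim_{N\to\infty}\frac1R\log\int e^{R\<U^N,\Phi\>}d\nu=\frac12\|\Phi\|^2\;,
\end{equation}
and the limit is uniform on compact subsets of $L^2$. By the first
bound, $\exp\{cR\<U^N,\Phi\>^2/\|\Phi\|^2\}$ has bounded
$\nu$-expectation. The entropy inequality then gives
\begin{equation}\label{l2}
\int\<U^N,\Phi\>^2f_t\,d\nu\le C\|\Phi\|^2\;.
\end{equation}

Let $\zeta$ be centered and let $S$ be a non-negative quadratic form in
the vector $\boldsymbol\zeta=(\zeta(\eta_x))_x$. Then
\begin{equation}\label{gauss}
\log\int e^S\,d\nu\le C\operatorname{tr}S\qquad
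\text{if }\|S\|_{\rm op}\le c\;.
\end{equation}
Indeed, write $S=|\Sigma\boldsymbol\zeta|^2$ and
$e^S=E[\exp\{\sqrt2\,\mb g\cdot\Sigma\boldsymbol\zeta\}]$ for a standard
Gaussian vector $\mb g$. Hoeffding's lemma bounds $\int e^Sd\nu$ by
$E[\exp\{C|\Sigma^*\mb g|^2\}]=\det(1-2C\Sigma\Sigma^*)^{-1/2}$.

For an involution $\sf T$ preserving $\nu$, let
$D_{\sf T}(f)=\int(\sqrt{f\circ{\sf T}}-\sqrt f)^2d\nu$. If
$V\circ{\sf T}=-V$, then
$\int Vf\,d\nu=\frac12\int V(f-f\circ{\sf T})\,d\nu$, and by Schwarz
inequality
\begin{equation}\label{ibp}
\Big|\int Vf\,d\nu\Big|^2\le D_{\sf T}(f)\int|V|^2f\,d\nu\;.
\end{equation}

We claim that, for all $z$, $v$ and $q$,
\begin{equation}\label{move}
\sum_xD_{T_{x,x+z,v}}(f)\le C\,\frac{(M+|z|)^2}{N^2}D_N(f)\;,\qquad
\sum_xD_{T_{x,q}}(f)\le\frac C{N^2}D_N(f)\;.
\end{equation}
Call the first sum $\delta_v(z)^2$. Then
\[
D_N(f)=\frac{N^2}4\sum_{z,v}p^s_N(z,v)\,\delta_v(z)^2
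+\frac{N^2}4\sum_{x,q}D_{T_{x,q}}(f)\;,
\]
which gives the second bound. The transposition of the endpoints of a
path is a product of transpositions of its steps, each used at most
twice. Hence $\delta_v(z_1+\dots+z_j)\le2\sum_i\delta_v(z_i)$. For
$z\in\Lambda_M$, write $z=z'+(z-z')$ and average over the at least $M^d$
points $z'\in\Lambda_M\cap(z+\Lambda_M)$. As $p^s_N\ge cM^{-d-2}$ on
$\Lambda_M$, this gives $\delta_v(z)^2\le C(M/N)^2D_N(f)$. A general $z$
is a sum of at most $1+|z|/M$ elements of $\Lambda_M$, and \eqref{move}
follows.

\subsection{Linear terms}
Let $e_k(x)=e^{2\pi ik\cdot x/N}$. For a centered $\zeta$ and
$k\in\bb Z^d$, set
\[
Z_\zeta(k)=\frac1{\eps N^d}\sum_xe_k(x)\,\zeta(\eta_x)\;.
\]

\begin{lemma}\label{linear}
The variables $\sup_{t\le T}|Z_\zeta(k)(\eta(t))|$ are tight. If $\zeta$
is fast, then $\int_0^T|Z_\zeta(k)(\eta(t))|^2dt\to0$ in probability.
Moreover, in this case $Z_\zeta(k)(\eta(s))\to0$ in probability along
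any subsequence on which $D_N(f_s)=O(R)$.
\end{lemma}

\begin{proof}
By Hoeffding's inequality, $\nu(|Z_\zeta(k)|>L)\le4e^{-cL^2R}$. The
first assertion follows from \eqref{visit}, \eqref{transfer} and
$\log N=o(R)$. For the others, in view of \eqref{prod}, it suffices to
write $Z_\zeta(k)=Z'+Z''$, where $\sup_t|Z''(\eta(t))|\to0$ in
probability and, uniformly over densities $f$,
\begin{equation}\label{zprime}
R\int|Z'|^2f\,d\nu\le C+o(1)D_N(f)\;.
\end{equation}

Consider first a sum $X=(\eps N^d)^{-1}\sum_xc_x$, where $c_x$ is real,
bounded and odd under an involution ${\sf T}_x$ preserving $\nu$, and
where $|X\circ{\sf T}_x-X|\le C/(\eps N^d)$. In the identity
$RX^2=\eps\sum_xc_xX$, replace $X$ in the $x$-th term by
$(X+X\circ{\sf T}_x)/2$. The total error is $O(1)$ and each term becomes
odd. By \eqref{ibp} and Schwarz inequality,
\[
R\int X^2f\,d\nu\le C+C\Big(\sum_xD_{{\sf T}_x}(f)\Big)^{1/2}
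\Big(1+R\int X^2f\,d\nu\Big)^{1/2}\;,
\]
so that
\begin{equation}\label{odd}
R\int X^2f\,d\nu\le C+C\sum_xD_{{\sf T}_x}(f)\;.
\end{equation}

The linear part of a fast function is $J\cdot\bar\xi$ with
$J\in\mc K^\perp$. By Lemma \ref{site}, a fast function is thus a
combination of functions which are odd under a collision and of
monomials of degree at least two. For the former take $Z''=0$, and apply
\eqref{odd} and \eqref{move} to the real and imaginary parts.

Write a monomial as $\zeta_1\bar\xi(v)$, with $\zeta_1$ centered and
independent of $\xi(v)$. Let $\ell=\lceil\sqrt N\rceil$, let
$\bar\eta^\ell(x,v)$ be the average of $\bar\eta(\cdot,v)$ over
$x+\Lambda_\ell$, and put
\[
Z''=\frac1{\eps N^d}\sum_xe_k(x)\,\zeta_1(\eta_x)\,\bar\eta^\ell(x,v)\;.
\]
Then $Z'$ is an average over $z\in\Lambda_\ell$ of sums to which
\eqref{odd} applies with ${\sf T}_x=T_{x,x+z,v}$. Since $M+\ell=o(N)$,
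\eqref{move} gives \eqref{zprime}. Finally, condition on the particles
of velocity $v$ and use Hoeffding's lemma and \eqref{gauss}. For each
fixed $\gamma\in\bb R$,
\[
\int e^{\gamma R\operatorname{Re}Z''}d\nu\le
\int\exp\Big\{C\gamma^2\eps^2\sum_x\bar\eta^\ell(x,v)^2\Big\}d\nu
\le e^{C\gamma^2R/\ell^d}\;,
\]
and likewise for the imaginary part. Hence
$R^{-1}\log\nu(|Z''|>\alpha)\to-\infty$ for all $\alpha>0$, and we
conclude by \eqref{visit} and \eqref{transfer}.
\end{proof}

A centered $\zeta$ is the sum of a fast function and of $G\cdot\bar\xi$,
where $G\in\mc K$ and $(G,U^N)=\zeta[Y^N]$. Hence
\begin{equation}\label{first}
Z_\zeta(k)-\int_{\bb T^d}e^{2\pi ik\cdot u}\,\zeta[Y^N(u)]\,du
\;\longrightarrow\;0\quad\text{in $L^2(0,T)$, in probability.}
\end{equation}

\subsection{Quadratic terms}
For functions $V$, $V'$ of $(t,\eta)$, which may depend on $N$ and $n$,
we write $V\approx V'$ if for all $\alpha>0$
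\[
\lim_{n\to\infty}\limsup_{N\to\infty}\bb P_{\mu^N}\Big(\sup_{t\le T}
\Big|\int_0^t(V-V')(s,\eta(s))\,ds\Big|>\alpha\Big)=0\;.
\]
The relations proved in this subsection hold, with the proofs given,
after multiplication by deterministic continuous functions $c_N(t)$ with
$|c_N|\le1$.

\begin{lemma}\label{crit}
Let $V$ and $S\ge0$ be functions on $X_N$, depending on $n$, such that
$|V|\le N^C$ and $|\int Vf\,d\nu|^2\le D_N(f)\int Sf\,d\nu$ for all
densities $f$. Suppose that for each $\gamma>0$, and all $n$ large
enough, $\log\int e^{\gamma S}d\nu=o(R)$. Then $R^{-1}c_NV\approx0$.
\end{lemma}

\begin{proof}
By \eqref{fk}, the variable
$\exp\int_0^t\{2\gamma\operatorname{Re}(c_NV)-\gamma^2S\}\,ds$ has
$\bb P_\nu$-expectation at most one. By Schwarz and Jensen inequalities
and by stationarity, for $n$ large,
\[
\bb E_\nu\Big[e^{\gamma\int_0^t\operatorname{Re}(c_NV)ds}\Big]\le
\Big(\int e^{\gamma^2TS}d\nu\Big)^{1/2}=e^{o(R)}\;.
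\]
The same holds with $-c_N$ and $\pm ic_N$ in place of $c_N$. Since
$|V|\le N^C$, the supremum over $t$ may be restricted to polynomially
many times. The $\bb P_\nu$-probability of the event in the definition
of $\approx$ is therefore at most $\exp\{-\gamma\alpha R/4+o(R)\}$.
Apply \eqref{transfer} and let $\gamma\uparrow\infty$.
\end{proof}

If $\zeta$ is in the range of $L^c$, then by \eqref{ibp} and
\eqref{move} the lemma applies to $\sum_xe_k(x)\zeta(\eta_x)$ with the
constant $S=CN^{d-2}$. Thus
\begin{equation}\label{range}
\frac1R\sum_xe_k(x)\,\zeta(\eta_x)\approx0\qquad
\text{for $\zeta$ in the range of $L^c$.}
\end{equation}

For $h:\bb T_N^d\to\bb C$, let $\hat h(k)=\sum_zh(z)e_k(z)$, where $k$
runs over $(-N/2,N/2]^d\cap\bb Z^d$.

\begin{proposition}\label{quad}
Fix a centered $\zeta$, $v\in\mc V$ and $j\in\bb Z^d$. Let $h=h_N$ be
supported on $\Lambda_M$, and assume one of the following:
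\begin{itemize}
\item[(i)] $h(0)=0$ and $|h|\le CM^{-d}$;
\item[(ii)] $a>0$, $h=\mb 1_{\{0\}}$ and $\zeta$ does not depend on
$\xi(v)$.
\end{itemize}
Then
\[
\frac1R\sum_{x,z}e_j(x)\,h(z)\,\zeta(\eta_x)\,\bar\eta(x+z,v)\approx
\hat h(0)\int_{\bb T^d}e^{2\pi ij\cdot u}\,\zeta[Y^N]\;
\chi_v\,(P_nY^N)_v\,du\;.
\]
\end{proposition}

\begin{proof}
Write $h=h^\le+h^>$, separating the modes $|k|\le n$ and $|k|>n$. The
contribution of $h^\le$ is exactly
\[
\sum_{|k|\le n}\hat h(k)\,Z_\zeta(j+k)\,Z_{\bar\xi(v)}(-k)\;.
\]
Here $\hat h(k)=\hat h(0)+O(nM/N)$. By Lemma \ref{linear} and
\eqref{first}, this sum may be replaced by the right hand side of the
statement. It remains to discard $h^>$.

Let $\omega(k)=|\Lambda_M|^{-1}\sum_{w\in\Lambda_M}|e_k(w)-1|^2$. The
formula for the Dirichlet kernel gives
$\omega(k)\ge c\min\{1,M|k|/N\}^2$. For $w\in\Lambda_M$ define $g_w$ by
\[
\hat g_w(k)=\mb 1\{|k|>n\}\,\hat h(k)\,\frac{e_k(-w)-1}{\omega(k)}\;.
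\]
Then $g_0=0$,
\begin{equation}\label{gw}
|\hat g_w(k)|\le C\,\mb 1\{|k|>n\}\,|\hat h(k)|
\Big(1+\frac N{M|k|}\Big)\;,
\end{equation}
and every $\phi:\bb T_N^d\to\bb R$ satisfies
\begin{equation}\label{flow}
\sum_zh^>(z)\phi(x+z)=\frac1{|\Lambda_M|}\sum_{w\in\Lambda_M}\sum_z
g_w(z)\,[\phi(x+z+w)-\phi(x+z)]\;.
\end{equation}

In case (ii) we apply \eqref{flow} to $\phi=\bar\eta(\cdot,v)$. In case
(i) the flow has to avoid the site $x$. Fix a unit lattice vector
$\mb e$ and, for each $x$, apply \eqref{flow} to the function which
equals $\bar\eta(x+\mb e,v)$ at $x$ and $\bar\eta(\cdot,v)$ elsewhere.
Since $|h^>(0)|=|h^\le(0)|\le Cn^dN^{-d}$, this changes the sum over $x$
by $O(n^d)=o(R)$.

Multiply by $e_j(x)\zeta(\eta_x)$ and sum over $x$. In case (i),
separate the terms $z=0$ and $z=-w$ from the others. We obtain an
average $V$, over $w$, of at most three sums of the form
\[
\sum_yF(y)\,[\eta(y+w',v)-\eta(y,v)]\;,\qquad
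F(y)=\sum_zg(z)\,e_j(y-z)\,\zeta(\eta_{y-z})\;,
\]
with $|w'|\le CM$. In case (ii), $w'=w$ and $g=g_w$. In case (i), the
three pairs $(w',g)$ are
\[
\big(w,\;g_w\mb 1_{\{0,-w\}^c}\big)\;,\qquad
\big(w-\mb e,\;g_w(0)\mb 1_{\{\mb e\}}\big)\;,\qquad
\big(w+\mb e,\;g_w(-w)\mb 1_{\{-w\}}\big)\;.
\]
In all cases $F(y)$ does not depend on $\eta(y,v)$ or $\eta(y+w',v)$.
Moreover, $\|g\|_{\ell^2}\le\|g_w\|_{\ell^2}$ and
$\|\hat g\|_\infty\le3\|\hat g_w\|_\infty$, because
$\|g_w\|_\infty\le\|\hat g_w\|_\infty$.

By \eqref{ibp}, \eqref{move} and Schwarz inequality,
$|\int Vf\,d\nu|^2\le D_N(f)\int Sf\,d\nu$, where $S$ is $C(M/N)^2$
times the average of the forms $\sum_y|F(y)|^2$. Each of these is a
quadratic form in $(\zeta(\eta_x))_x$, with norm at most
$\|\hat g\|_\infty^2$ and trace $N^d\|g\|_{\ell^2}^2$. By \eqref{gw},
\[
\|S\|_{\rm op}\le C\Big(\frac{M^2}{N^2}+\frac1{n^2}\Big)\;,\qquad
\operatorname{tr}S\le CM^2N^{d-2}\|h\|^2_{\ell^2}
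+C\sum_{k\ne0}\frac1{|k|^2}\;.
\]
The last sum is $O(N^{d-2}+\log N)$. The preceding term is
$O(1+N^{d-2})$ in case (i) and $O(N^{-2a}R)$ in case (ii). So
$\operatorname{tr}S=o(R)$ by \eqref{scales}. Given $\gamma$,
\eqref{gauss} applies to $\gamma S$ for $n$ large, and Lemma \ref{crit}
shows that $V/R\approx0$.
\end{proof}

\section{Proof of the incompressible limit}\label{sec4}

We prove Theorem \ref{main} in this section. Write $\mc L^+=\mc L_N$ and
$\mc L^-=\mc L_N^*$, and let
$\Gamma^\pm(F)=\mc L^\pm F^2-2F\mc L^\pm F$.

\subsection{The generator on test functions}

\begin{proposition}\label{gen}
Let $G$ be a test function and $G_t=e^{-tA/\eps}G$. There are functions
$F^\pm_t$ on $X_N$, smooth in $t$, such that $\Gamma^\pm(F^\pm_t)\le CR$
and
\begin{gather}
\sup_{t\le T}\big|R^{-1}F^\pm_t(\eta(t))-\<W^N_t,G\>\big|\to0
\quad\text{in probability},\label{g1}\\
R^{-1}(\pm\partial_t+\mc L^\pm)F^\pm_t\approx
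-\mc E(Y^N,G_t)\pm\mc B(Y^N,P_nY^N,G_t)\;,\label{g2}\\
R^{-1}\big(e^{-F^\pm_t}\mc L^\pm e^{F^\pm_t}-\mc L^\pm F^\pm_t\big)
\approx\mc E(G_t,G_t)\;.\label{g3}
\end{gather}
\end{proposition}

\begin{proof}
Passing from $\mc L^+$ to $\mc L^-$ reverses the drifts. This changes
the signs of $\mc D$, $A$, $J_G$ and $\mc B$, and preserves $\mc E$. The
replacements of Section \ref{sec3} concern functions of the
configuration, whichever generator produced them. It is therefore enough
to treat the sign $+$.

The function $G_t$ has a fixed finite set of Fourier modes, with bounded
coefficients. So every expression below is a finite combination, with
bounded deterministic coefficients, of expressions considered in Section
\ref{sec3}. We write $Y=Y^N$ and $J=J_{G_t}$. In sums over $x$,
functions on $\bb T^d$ are evaluated at $x/N$.

\smallskip
\emph{Step 1: linear functions.} Let $G'$ be a trigonometric polynomial
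with values in $\bb R^{\mc V}$. Dropping the index $v$, we have
\[
\eta(x)[1-\eta(y)]=\chi+(1-\theta)\bar\eta(x)-\theta\bar\eta(y)
-\bar\eta(x)\bar\eta(y)\;.
\]
Use a Taylor expansion in the linear terms, and the symmetry
$(x,z)\mapsto(x+z,-z)$ in the quadratic one. This gives
\begin{multline}\label{lin}
N^2\mc L_N^{ex}\Big(\eps\sum_xG'\cdot\bar\eta_x\Big)
=\sum_x\big\{(1-2\theta)\mc DG'+\eps\Delta G'+\eps\, o(1)\big\}
\cdot\bar\eta_x\\
-\eps N^2\sum_{x,z,v}p^o_N(z,v)
\Big[G'_v\Big(\frac{x+z}N\Big)-G'_v\Big(\frac xN\Big)\Big]
\bar\eta(x,v)\,\bar\eta(x+z,v)\;.
\end{multline}
Here $o(1)$ is a trigonometric polynomial with the same modes as $G'$
and with vanishing coefficients. On the mode $j$, the last sum has
kernel $h(z)=\eps N^2p^o_N(z,v)[e_j(z)-1]$. This kernel satisfies
condition (i) of Proposition \ref{quad}, and
$\hat h(0)=2\pi i\,j\cdot v+o(1)$.

Let $F^0_t=\eps\sum_xG_t\cdot\bar\eta_x$. This function is invariant
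under collisions, and $\partial_tF^0_t=-\sum_xAG_t\cdot\bar\eta_x$. By
\eqref{lin}, Lemma \ref{linear} and Proposition \ref{quad},
\begin{equation}\label{step1}
\frac1R(\partial_t+\mc L_N)F^0_t\approx\<Y,\Delta G_t\>
-\<Y\,P_nY,\chi\mc DG_t\>+\frac1R\sum_xJ\cdot\bar\eta_x\;.
\end{equation}
By Lemma \ref{site} and \eqref{range}, the last term may be replaced by
$R^{-1}\sum_x\mc N\Psi_J(\eta_x)$.

\smallskip
\emph{Step 2: the case $a>0$.} Decompose the derivative of the
multilinear polynomial $\Psi_J$ with respect to $\bar\xi(v)$ as
$\beta_v+\psi_v$, where $\beta_v$ is a constant and $\psi_v$ is
centered. Both are linear in $J$. The function $\psi_v$ does not depend
on $\xi(v)$, the vector $\beta$ belongs to $\mc K^\perp$, and
$\mc N\Psi_J=\sum_v\psi_v\bar\xi(v)$. We claim that
\begin{equation}\label{second}
\sum_v\psi_v[U]\,\chi_vU'_v=\frac12\big((1-2\theta)UU',J\big)
\qquad\text{for }U,U'\in\mc K\;.
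\end{equation}
Both sides are symmetric bilinear forms, so we may take $U'=U$. The
product measure with chemical potential $\lambda+sU$ is invariant under
collisions. It thus gives the same mean to $\mc N\Psi_J$ and to
$J\cdot\bar\xi$. Under this measure $\bar\xi(v)$ has mean
$s\chi_vU_v+\frac12s^2\chi_v(1-2\theta_v)U_v^2+O(s^3)$. Comparing the
coefficients of $s^2$ proves \eqref{second}.

If $a>0$, case (ii) of Proposition \ref{quad} and \eqref{second} give
\[
\frac1R\sum_x\mc N\Psi_J(\eta_x)\approx
\frac12\<(1-2\theta)Y\,P_nY,J\>\;.
\]
Since $(1-2\theta)^2-2\chi=1-6\chi$, this and \eqref{step1} prove
\eqref{g2} for $F^+=F^0$. Property \eqref{g1} follows from Lemma
\ref{linear}.

\smallskip
\emph{Step 3: the case $a=0$.} Now $M=N\eps\to\infty$. The number
$\gamma_N=M^2\sum_{z\ne0}p_N(z,v)$ does not depend on $v$ and tends to
$6$. Let
\[
F^+_t=F^0_t+F^1_t\;,\qquad
F^1_t=\frac{\eps^2}{\gamma_N}\sum_x\Psi_J(\eta_x)\;.
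\]
The function $F^1_t$ is invariant under collisions. Since $\Psi_J$ is
fast and $\partial_tJ=O(\eps^{-1})$, Lemma \ref{linear} gives \eqref{g1}
and $R^{-1}\partial_tF^1_t\approx0$. A jump changes at most one variable
at each site, so that
\[
\mc L_NF^1_t=\frac{M^2}{\gamma_N}\sum_{x,v}
\{\beta_v+\psi_v(\eta_x)\}\,\mc L_N^{ex}\eta(x,v)\;.
\]

The part containing $\beta$ is $\eps/\gamma_N$ times \eqref{lin} with
$G'=\beta$. Divided by $R$, it is
\[
\approx\frac16\<Y,(1-2\theta)\mc D\beta\>=-\frac16\<J_Y,\beta\>
=-\frac16\int_{\bb T^d}E_m[\Psi_{J_Y}\,\mc N\Psi_J]\,du\;.
\]
Only finitely many modes of $Y$ enter here. We used \eqref{first},
$\beta\in\mc K^\perp$ and Lemma \ref{site}. This is the correction in
$-\mc E(Y,G_t)$.

For the other part, a direct computation gives
\begin{multline*}
\frac{M^2}{\gamma_N}\mc L_N^{ex}\eta(x,v)=-\bar\eta(x,v)\\
+\frac{M^2}{\gamma_N}\sum_{z\ne0}
\big\{p^s_N(z,v)-p^o_N(z,v)[1-2\eta(x,v)]\big\}\,\bar\eta(x+z,v)\;.
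\end{multline*}
The first term produces $-\sum_x\mc N\Psi_J(\eta_x)$, which cancels the
term left over in Step 1. Case (i) of Proposition \ref{quad} applies to
the other two, because $\psi_v$ and $[1-2\xi(v)]\psi_v$ are centered.
The odd kernel has mass zero and contributes nothing. The even kernel
has mass one, and by \eqref{second} it contributes
$\frac12\<(1-2\theta)Y\,P_nY,J\>$. This proves \eqref{g2}.

\smallskip
\emph{Step 4: the exponential.} In both cases $F^+_t$ is invariant under
collisions and changes by $O(\eps M/N)$ in a jump. The jumps which
involve a given site have total rate $O(N^2/M^2)$. Hence
$\Gamma=\Gamma^+(F^+_t)\le CR$, and the left hand side of \eqref{g3}
equals $\Gamma/(2R)+o(1)$. Changing $\eta$ at one site changes
$\Gamma/R$ by $O(N^{-d})$. By the bounded differences inequality,
\[
\nu\big(|\Gamma-E_\nu[\Gamma]|>\alpha R\big)\le2e^{-c\alpha^2N^d}\;.
\]
Since $R=o(N^d)$, the entropy inequality shows that
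$R^{-1}\int|\Gamma-E_\nu[\Gamma]|f_t\,d\nu\to0$ uniformly in $t$.

If $a>0$, a Taylor expansion gives
$E_\nu[\Gamma]/(2R)=\|\nabla G_t\|^2+o(1)$. If $a=0$, a jump from $x$ to
$x+z$ of a particle of velocity $v$ changes $F^1_t$ by
$\eps^2\gamma_N^{-1}\{\psi_v(\eta_{x+z})-\psi_v(\eta_x)+o(1)\}$. These
two variables are centered, independent of each other, and independent
of the rate of the jump. They add to $E_\nu[\Gamma]/(2R)$, up to $o(1)$,
\[
\frac1{\gamma_N}\int_{\bb T^d}\sum_v\chi_vE_m[\psi_v^2]\,du
=\frac1{\gamma_N}\int_{\bb T^d}E_m[\Psi_J\,\mc N\Psi_J]\,du\;.
\]
This proves \eqref{g3}.
\end{proof}

\subsection{Tightness}
The Dynkin martingale of $F^+_t/R$ has predictable quadratic variation
$O(1/R)$. By \eqref{g1} and \eqref{g2}, the increment
$\<W^N_t-W^N_0,G\>$ is the time integral of the right hand side of
\eqref{g2}, up to an error which vanishes in probability, uniformly in
$t$, as $N\uparrow\infty$ and then $n\uparrow\infty$. For fixed $n$, the
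supremum in time of the integrand is tight by Lemma \ref{linear}. So is
$\<W^N_0,G\>$. Hence the laws of $W^N$ are tight, and every limit point
is carried by continuous paths in $\mc X$.

Since $Y^N(\eta(s))=e^{-sA/\eps}W^N_s$, for fixed $n$ the right hand
sides of \eqref{g2} and \eqref{g3} are finite sums of terms
$e^{i\omega s/\eps}\pi(W^N_s)$, where $\pi$ is a polynomial in finitely
many Fourier coefficients. By the asymptotic equicontinuity just proved,
the terms with $\omega\neq0$ have vanishing time integrals. We may
therefore replace these right hand sides by
$-\bE(W^N_s,G)\pm\bB(W^N_s,P_nW^N_s,G)$ and $\bE(G,G)$. In particular,
up to an error of the kind described above,
\begin{equation}\label{approx}
\<W^N_t-W^N_0,G\>=\int_0^t
\big\{-\bE(W^N_s,G)+\bB(W^N_s,P_nW^N_s,G)\big\}\,ds\;.
\end{equation}
From now on we work along a subsequence converging to $\bb Q$.

\subsection{The energy inequality}
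Let
\[
\sigma^N_t=R^{-1}\log f_t(\eta(t))\;.
\]
For any two probability measures,
$\int|\log(d\mu/d\mu')|\,d\mu\le H_N(\mu|\mu')+1$. Hence $\sigma^N_t$ is
bounded in $L^1$, and tight.

\begin{lemma}\label{stoch}
Let $s<t$, and let $(W,\sigma_s,\sigma_t)$ be a limit point in law of
$(W^N,\sigma^N_s,\sigma^N_t)$. Almost surely,
\[
\frac12\|W_t\|^2\le\sigma_t\le\sigma_s-\int_s^t\bE(W_\tau,W_\tau)\,d\tau\;.
\]
\end{lemma}

\begin{proof}
Let $G$ be a test function and $\psi=d\nu^N_{G_t}/d\nu$. The ratio
$(\psi/f_t)(\eta(t))$ has expectation at most one. By Markov inequality
and \eqref{mgf},
\[
\sigma^N_t\ge\<W^N_t,G\>-\tfrac12\|G\|^2-o_P(1)\;,
\]
where $o_P(1)$ vanishes in probability. Pass to the limit and optimize
over a countable set of test functions to obtain the first inequality.

For the second, let
\[
\mc Z=\exp\Big\{F^-_s(\eta(s))-F^-_t(\eta(t))-\int_s^t
\big(-\partial_\tau F^-_\tau+e^{-F^-_\tau}\mc L^-e^{F^-_\tau}\big)
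(\eta(\tau))\,d\tau\Big\}\;.
\]
Under $\bb P_\nu$ the reversed process has generator $\mc L^-$, and
$\mc Z$ is the value of an exponential martingale for it. Thus
$\bb E_\nu[\mc Z\,|\,\eta(t)]=1$. On $[s,t]$, the law $\bb P_{\mu^N}$
has density $f_s(\eta(s))$ with respect to $\bb P_\nu$. Hence
\begin{equation}\label{ft}
\bb E_{\mu^N}\Big[\mc Z\,\frac{f_t(\eta(t))}{f_s(\eta(s))}\Big]\le
\bb E_\nu\big[\mc Z\,f_t(\eta(t))\big]=1\;,
\end{equation}
and $\sigma^N_t-\sigma^N_s+R^{-1}\log\mc Z\le o_P(1)$.

Compute $R^{-1}\log\mc Z$ by Proposition \ref{gen} with the sign $-$,
and use \eqref{approx} for $\<W^N_s-W^N_t,G\>$. The terms in $\bB$
cancel, and we get
\[
\sigma^N_t-\sigma^N_s+\int_s^t\big\{2\bE(W^N_\tau,G)-\bE(G,G)\big\}\,d\tau
\le o_P(1)\;.
\]
Adding these inequalities over a partition of $[s,t]$, we may replace
$G$ by a step function of $\tau$. Pass to the limit. The supremum of the
integral over a suitable countable family of step functions is
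$\int_s^t\bE(W_\tau,W_\tau)\,d\tau$.
\end{proof}

The next result, proved in Section \ref{sec5}, says that at typical
times all the entropy is visible in the macroscopic field.

\begin{proposition}\label{loc}
Fix $s$ and a subsequence on which $D_N(f_s)=O(R)$. Every limit point
$(W,\sigma_s)$ of $(W^N,\sigma^N_s)$ along it satisfies
$\sigma_s\le\frac12\|W_s\|^2$ almost surely.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} {\rm(a)}]
Apply Lemma \ref{stoch} with $s=0$ to a countable dense set of times
$t$. The norm is lower semicontinuous on $\mc X$. So $\bb Q$-almost
every path is in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$, and is therefore
weakly continuous. Since $|\bB(U,U',G)|\le C_G\|U\|\,\|U'\|$, letting
$N\uparrow\infty$ and then $n\uparrow\infty$ in \eqref{approx} gives
\eqref{eq}.

By \eqref{prod} and Fatou's lemma, $\liminf_ND_N(f_s)/R<\infty$ for
almost every $s$. For such an $s$, Lemma \ref{stoch} and Proposition
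\ref{loc} show that $\bb Q$-almost surely \eqref{en} holds for a
countable dense set of times $t$. By lower semicontinuity it holds for
all $t\geq s$. Fubini's theorem concludes the proof.
\end{proof}

\subsection{The relative entropy}
Assume now that $H_N(\mu^N|\nu^N_\Phi)=o(R)$. By \eqref{mgf}, for all
$G\in\mc H$,
\[
\frac1R\log\int e^{R\<U^N,G\>}\,d\nu^N_\Phi\to\<\Phi,G\>+\frac12\|G\|^2\;.
\]
Apply this to $\pm\alpha G$, use the entropy inequality and let
$\alpha\downarrow0$. We find that $\<U^N,G\>\to\<\Phi,G\>$ in
$L^1(\mu^N)$. Since
\[
\sigma^N_0=\frac1R\log\frac{d\mu^N}{d\nu^N_\Phi}+\<U^N,\Phi\>
-\frac12\|\Phi\|^2+o(1)\;,
\]
it follows that $\sigma^N_0\to\frac12\|\Phi\|^2$ in $L^1$. In
particular, $H_N(\mu^N|\nu)=O(R)$ and $W_0=\Phi$. Lemma \ref{stoch}
gives \eqref{en} for $s=0$, which proves (b).

To prove (c), let $\psi_t=d\nu^N_t/d\nu$, so that
\[
R^{-1}H_N(\mu^NS^N_t|\nu^N_t)=\bb E_{\mu^N}[\sigma^N_t]
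-R^{-1}\bb E_{\mu^N}[\log\psi_t(\eta(t))]\;.
\]
Under $\bb Q$ we have $\|W_t\|\le\|\Phi\|$. By Jensen inequality,
\eqref{mgf} and \eqref{l2}, the previous expression is bounded uniformly
in $N$ and $t$. We claim that for each $t$
\begin{equation}\label{lower}
\liminf_{N\to\infty}R^{-1}\bb E_{\mu^N}[\log\psi_t(\eta(t))]\ge
\frac12E_{\bb Q}\big[\|W_t\|^2\big]\;.
\end{equation}

Let $\Phi_1,\Phi_2,\dots$ be dense in the support of the law of $W_t$,
for the norm topology of $\mc H$. Given $\alpha>0$, choose a compact set
of positive measure within distance $\alpha$ of $\Phi_i$, and let
$\Phi_i'$ be its barycenter. Restrict the mixture to this set. Its orbit
under $\bb G$ is compact, so Jensen inequality and \eqref{mgf} give
\[
R^{-1}\log\psi_t(\eta(t))\ge\<W^N_t,\Phi'_i\>
-\tfrac12(\|\Phi_i\|+\alpha)^2-o(1)\;.
\]
Take the maximum over $i\le I$, and then expectations. By \eqref{l2} we
may let $N\uparrow\infty$. Letting $\alpha\downarrow0$ and then
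$I\uparrow\infty$ proves \eqref{lower}.

The variables $\sigma^N_t$ are uniformly integrable. Indeed,
$\sigma^N_0$ converges in $L^1$,
$\bb E_{\mu^N}[e^{-R\sigma^N_t}]\le1$, and
$\bb E_{\mu^N}[e^{R(\sigma^N_t-\sigma^N_0)}]\le1$ by \eqref{ft} with
$\mc Z=1$. By \eqref{lower}, the entropy at time $t$ is therefore $o(R)$
along any subsequence all of whose limit points satisfy
$\sigma_t\le\frac12\|W_t\|^2$.

By Lemma \ref{stoch}, this is the case if the energy equality holds
between $0$ and $t$. By Proposition \ref{loc}, it is also the case if
$D_N(f_t)=O(R)$. Hence, for all $t$ and $L$,
\[
\mb 1\{D_N(f_t)\le LR\}\;R^{-1}H_N(\mu^NS^N_t|\nu^N_t)\to0\;.
\]
The set of times at which $D_N(f_t)>LR$ has measure at most $C_0/L$, by
\eqref{prod}. Integrate in $t$, use dominated convergence, and let
$L\uparrow\infty$. This concludes the proof of Theorem \ref{main}. \qed

\section{Local equilibrium}\label{sec5}

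We prove Proposition \ref{loc} in this section. We use the logarithmic
Sobolev inequality of Lee and Yau \cite[Theorem 5]{ly} for the
Bernoulli--Laplace model. Let $E$ be the uniform expectation over the
configurations of $K$ particles on $\ell$ sites, $0<K<\ell$, and let
$T_{x,y}$ exchange the sites $x$ and $y$. There is a universal constant
$C$ such that, for all $g\ge0$,
\begin{equation}\label{lsi}
E\Big[g\log\frac g{E[g]}\Big]\le\frac C\ell\,
\log\frac{\ell^2}{K(\ell-K)}\;
\sum_{x,y}E\Big[\big(\sqrt{g\circ T_{x,y}}-\sqrt g\big)^2\Big]\;.
\end{equation}

Write $f=f_s$ and fix a large integer $\kappa$. The constants below do
not depend on $\kappa$. Divide $\bb T^d_N$ into $\kappa^d$ boxes with
sides $N/\kappa+O(1)$. Let $K_{\Lambda,v}$ be the number of particles of
velocity $v$ in the box $\Lambda$, and let $\bar f$ be the conditional
expectation of $f$ given all these numbers. Given these numbers, $\nu$
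is a product of uniform measures. By subadditivity of the entropy,
$\int f\log(f/\bar f)\,d\nu$ is at most the sum over $(\Lambda,v)$ of
the expected entropy of $f$ in the corresponding factor.

Let $\delta=\kappa^{-d-1}$. When
$K_{\Lambda,v}/|\Lambda|\in[\delta,1-\delta]$ we apply \eqref{lsi}. By
\eqref{move}, these terms add up to at most
$C\kappa^{-2}\log\kappa\;D_N(f)$. Otherwise we bound the left hand side
of \eqref{lsi} by
\[
\log\binom\ell K\,E[g]\le C\,\ell\,\delta\log(1/\delta)\,E[g]\;.
\]
The second event has $\nu$-probability at most $2e^{-c|\Lambda|}$. By
\eqref{transfer}, its probability under $f\,d\nu$ is at most
$CR/|\Lambda|$. These terms thus add up to at most
$C\kappa^d\delta\log(1/\delta)R$. Since $D_N(f)=O(R)$, we obtain
\begin{equation}\label{coarse}
\limsup_{N\to\infty}\frac1R\int f\,\Big|\log\frac f{\bar f}\Big|\,d\nu
\le C\,\frac{\log\kappa}\kappa\;.
\end{equation}

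The density $\bar f$ is at most the inverse of the $\nu$-probability of
the observed particle numbers. A binomial variable with parameters
$\ell$, $\theta$ takes the value $K$ with probability at least
$(\ell+1)^{-1}e^{-\ell I}$. Here $I$ is the relative entropy of the
Bernoulli law of parameter $K/\ell$ with respect to that of parameter
$\theta$. Let $E_\kappa$ be the orthogonal projection of
$L^2(\bb T^d;\bb R^{\mc V})$ on the functions which are constant on the
rescaled boxes. A Taylor expansion of $I$ gives
\[
\frac1R\log\bar f\le\frac12\|E_\kappa U^N\|^2
+C\eps\|E_\kappa U^N\|_{L^\infty}^3+C\kappa^d\,\frac{\log N}R\;.
\]
By \eqref{l2}, $\|E_\kappa U^N\|_{L^\infty}$ is tight for fixed
$\kappa$. The last two terms therefore vanish in probability.

Finally, at time $s$,
\[
\|E_\kappa U^N\|\le\|P_nW^N_s\|+\|(1-\Pi)P_nU^N\|
+\|E_\kappa(1-P_n)U^N\|\;.
\]
The second term vanishes in probability by the last assertion of Lemma
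\ref{linear}. Let $\{\phi_i\}$ be the orthonormal basis of the range of
$E_\kappa$ formed by the normalized indicators of the boxes, one for
each velocity. By \eqref{l2}, the third term has second moment at most
$C\sum_i\|(1-P_n)\phi_i\|^2$. This vanishes as $N\uparrow\infty$ and
then $n\uparrow\infty$. Together with \eqref{coarse}, these bounds show
that the event $\sigma_s>\frac12\|W_s\|^2+\alpha$ has probability at
most $C\log\kappa/(\alpha\kappa)$. It remains to let
$\kappa\uparrow\infty$. \qed

\section{The limit equation}\label{sec6}

The form $\bB$ is symmetric in its first two arguments. For test
functions it satisfies the cyclic identity (compare \cite{jl})
\begin{equation}\label{cyc}
\bB(U,U',G)+\bB(U',G,U)+\bB(G,U,U')=0\;.
\end{equation}
Indeed, in the cyclic sum for $\mc B$, the terms containing $\mc D$ form
the integral of a derivative. The terms containing $A$, evaluated along
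the flow $e^{\tau A}$, form the derivative in $\tau$ of the bounded
function
$-\frac12\<(1-2\theta)(e^{\tau A}U)(e^{\tau A}U'),e^{\tau A}G\>$. Their
mean is thus zero. By density, \eqref{cyc} holds if one argument is a
test function and the other two are in $H^1$.

\subsection{Uniqueness}
We prove Corollary \ref{cor} by Serrin's argument \cite{ser}. Let
$|V|_p=\sup_\tau\|e^{\tau A}V\|_{L^p}$. By H\"older and
Gagliardo--Nirenberg inequalities, for all $g\in\bb G$,
\begin{equation}\label{tri}
|\mc B(gU,gV,gG)|\le C\,|V|_p\,\|U\|^{1-d/p}\,\|U\|_{H^1}^{d/p}\,
\|\nabla G\|\;.
\end{equation}
In particular, \eqref{cyc} and density give
\begin{equation}\label{cyc2}
\bB(V,V,U)=-2\bB(U,V,V)\;,\qquad\bB(V,V,V)=0
\end{equation}
whenever $U,V\in H^1$ and $|V|_p<\infty$.

Let $V$ be a weak solution satisfying \eqref{ps}, and $W$ any weak
solution. Let $\mc F_n$ be the Fej\'er means. They are symmetric,
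commute with $\bb G$ and contract every $L^p$. By \eqref{eq} and
\eqref{cyc},
\[
\frac d{dt}\<W,\mc F_nV\>=-2\bE(W,\mc F_nV)-2\bB(W,\mc F_nV,W)
+\bB(V,V,\mc F_nW)\;.
\]
Since $1/r+d/(2p)+1/2=1$, estimate \eqref{tri} allows us to let
$n\uparrow\infty$ by dominated convergence in $t$ and $g$. With $X=W-V$,
and using \eqref{cyc2}, we get
\[
\<W_t,V_t\>-\<W_0,V_0\>=-2\int_0^t\big\{\bE(W,V)+\bB(X,V,X)\big\}\,ds\;.
\]
The choice $W=V$ shows that $V$ satisfies the energy equality. If $W$ is
a Leray solution with $W_0=V_0$, it follows that
\begin{align*}
\frac12\|X_t\|^2+\int_0^t\bE(X,X)\,ds&\le2\int_0^t\bB(X,V,X)\,ds\\
&\le\int_0^t\big\{\|\nabla X\|^2+C(1+|V|_p^r)\|X\|^2\big\}\,ds\;.
\end{align*}
By Gronwall's lemma, $W=V$.

If $d\le2$, then $|V|_4\le C\|V\|^{1-d/4}\|V\|_{H^1}^{d/4}$, so every
weak solution satisfies \eqref{ps} with $p=4$. One exists by Theorem
\ref{main}. In all cases, then, the only limit point $\bb Q$ is the
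Dirac mass at a solution which satisfies the energy equality. The
corollary follows from Theorem \ref{main} (c) and \eqref{l2}. \qed

\subsection{The Navier--Stokes equation}
We prove Theorem \ref{thmns}. Write the elements of $\mc H$ as
$U_v=\varrho+v\cdot\mb u$. The corresponding momentum is
$\varphi=\chi B\,\mb u$, and
\[
A(\varrho,\mb u)=(1-2\theta)
\Big(\frac B{|\mc V|}\operatorname{div}\mb u\,,\;\nabla\varrho\Big)\;.
\]
Thus $\ker A$ consists of the pairs with $\varrho$ constant and
$\operatorname{div}\mb u=0$. On its orthogonal complement $\mb u$ is a
gradient, and the eigenvalues of $A$ on the mode $k$ are $\pm ic_0|k|$,
with $c_0\ne0$. Write $U=U^0+U^1$ for this decomposition. The momentum
of $(W^N)^0$ is $\mb P\varphi^N$.

Let $G=v\cdot\mb g$, with $\operatorname{div}\mb g=0$. The symmetry of
$\mc V$ and the condition on its fourth moments give
\[
\mc B(U,U,G)=c_*\int_{\bb T^d}\varphi\otimes\varphi:\nabla\mb g\;,
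\qquad\<U,G\>=\int_{\bb T^d}\varphi\cdot\mb g\;.
\]
Since $e^{\tau A}U^1$ has mean zero in $\tau$, the form $\bB$ vanishes
when two arguments lie in $\ker A$ and the third is orthogonal to it.
Following \cite{lm}, write $e^{\tau A}U^1=(\varrho,\nabla\phi)$. Since
$\mb g$ is orthogonal to gradients,
\[
\int\nabla\phi\otimes\nabla\phi:\nabla\mb g
=-\int\Delta\phi\;\nabla\phi\cdot\mb g
=-\frac{|\mc V|}{(1-2\theta)B}\,\frac d{d\tau}
\int\varrho\,\nabla\phi\cdot\mb g\;,
\]
and this has mean zero. Hence
\begin{equation}\label{nofeed}
\bB(U^1,U^1,G^0)=0\qquad\text{for all test functions }G^0\in\ker A\;.
\end{equation}
Consequently, if $W$ is a weak solution, the momentum of $W^0$ solves
\eqref{ns} and its density is constant in time. Conversely, a Leray
solution of \eqref{ns} and a constant density define a weak solution
with values in $\ker A$. The last assertion of the theorem thus follows
from Corollary \ref{cor}.

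It remains to transfer \eqref{en} from $W$ to $W^0$. It is enough to
show that $W^1$ satisfies the energy equality. The structure of the
resonances used for this is known from the low Mach number limit
\cite{mas,dan}. Testing \eqref{eq} with $P_nW^1$ gives
\[
\frac12\frac d{dt}\|P_nW^1\|^2+\|\nabla P_nW^1\|^2
=2\bB(W^0,W^1,P_nW^1)+\bB(W^1,W^1,P_nW^1)\;.
\]
In the first term on the right, only acoustic modes with equal $|k|$
interact. This term therefore equals $2\bB(W^0,P_nW^1,P_nW^1)$, which
vanishes by \eqref{cyc} and \eqref{nofeed}.

In the second term, the interacting modes satisfy $k_1+k_2+k_3=0$ and
$\pm|k_1|\pm|k_2|\pm|k_3|=0$, so they are collinear. This term is
therefore $\sum_L\bB(W_L,W_L,P_nW_L)$, where $L$ runs over the lines
through the origin and $W_L$ is the part of $W^1$ with modes in $L$.
Since $\sum_{k\in L\cap\bb Z^d\setminus\{0\}}|k|^{-2}\le C$, we have
$|W_L|_\infty\le C\|\nabla W_L\|$. By \eqref{tri}, each summand is
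bounded by $C\|W\|\,\|\nabla W_L\|^2$, which is summable in $L$ and
integrable in time. As $n\uparrow\infty$, each summand tends to
$\bB(W_L,W_L,W_L)$, which vanishes by \eqref{cyc2}. So $W^1$ satisfies
the energy equality between any two times. Subtracting it from
\eqref{en} concludes the proof. \qed

\end{document}
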